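\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Sharp global regularity in optimal partial transport]{Sharp global regularity in optimal partial transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

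\begin{abstract}
We consider optimal partial transport of any amount of mass between two bounded convex domains with disjoint closures. For positive continuous densities, we prove that the optimal map is a $W^{1,p}$ diffeomorphism between the active regions for every $p<\infty$, and that both free boundaries are $C^{1,1-\eps}$ up to the fixed boundaries. The domains need be neither smooth nor strictly convex. This was known only for $C^2$ uniformly convex domains and a single free boundary, that is, for the Monge-Amp\`ere obstacle problem. For that problem, with $C^{1,\alpha}$ domains and $C^\alpha$ densities, we also determine the optimal regularity. The map is log-Lipschitz. Wherever the free boundary meets the fixed boundary at an angle, the Hessian of the potential and the curvature of the free boundary blow up at exactly a logarithmic rate.
\end{abstract}

\maketitle

\section{Introduction}

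This paper concerns the boundary behaviour of convex solutions of the Monge-Amp\`ere obstacle problem
\begin{equation}\label{mao}
(Du)_\#\big(f\chi_{\{u>\frac12|x|^2\}}\big)=g,
\end{equation}
and of its version with two obstacles. We assume throughout that $\Om,\Om^*\subset\R^n$, $n\ge2$, are bounded open convex sets, that $f,g$ vanish outside $\ol\Om,\ol{\Om^*}$ respectively, and that
\begin{equation}\label{H}
d:=\dist(\Om,\Om^*)>0,\qquad \lambda^{-1}\le f\le\lambda\ \text{ in }\Om,\qquad \lambda^{-1}\le g\le\lambda\ \text{ in }\Om^*.
\end{equation}

Both problems come from optimal partial transport. Given $0<m\le\min\{\int f,\int g\}$, one minimises $\int|x-y|^2d\gamma$ among nonnegative measures $\gamma$ of mass $m$ whose marginals are dominated by $f$ and $g$. By the work of Caffarelli and McCann \cite{CM}, the minimiser is described by convex functions $u,v$ and a constant $L$. The map $Du$ sends $f\chi_U$ to $g\chi_V$, with inverse $Dv$, where
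\begin{equation}\label{UV}
U=\{x\in\Om: u(x)>\tfrac12|x|^2\},\qquad V=\{y\in\Om^*: v(y)>\tfrac12|y|^2-L\}
\end{equation}
are the active regions. The free boundaries are $\F=\Om\cap\p U$ and $\F^*=\Om^*\cap\p V$. When $m=\int g$ we have $V=\Om^*$, and $u$ solves \eqref{mao}.

For strictly convex domains, it is proved in \cite{CM} that $Du:\ol U\to\ol V$ is a homeomorphism and that $\F$ is locally $C^{1,\alpha}$, with inner normal
\[
\nu_\F(x)=\frac{Du(x)-x}{|Du(x)-x|}.
\]
Chen and Liu \cite{CL} removed strict convexity from the interior result, and Figalli \cite{F1} and Indrei \cite{I} treated overlapping domains. Interior $C^{2,\alpha}$ regularity of $\F$ for $C^2$ uniformly convex domains is due to Chen, Liu and X.-J. Wang \cite{CLWf}.

The work closest to ours is that of Chen, Liu and X. Wang \cite{CLX} on \eqref{mao}. For strictly convex domains they showed that the set of nontransverse intersection points
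\[
\p_{nt}\Om=\{x\in\p\Om\cap\ol\F:\ (Du(x)-x)\cdot(z-x)\le0\ \ \forall z\in\Om\}
\]
is empty. Their main theorem states that $u\in W^{2,p}(U)$ for all $p<\infty$ and $\ol\F\in C^{1,1-\eps}$, if the domains are $C^2$ and uniformly convex and the densities are continuous. They also gave a planar example with $u\notin C^{1,1}(\ol U)$.

More is known when there is no free boundary. After \cite{C96,CLW}, global $W^{2,p}$ estimates on arbitrary convex domains were obtained by Savin and Yu \cite{SY} for constant densities in the plane, by Collins and Tong \cite{CT} for Dini densities, and by Chen, Li and Wang \cite{CLiW} for continuous densities. These theorems do not apply to $U$ and $V$, which in general are not convex.

Our first aim is to remove all extra hypotheses on the domains and on the mass. We begin with the qualitative statement.

\begin{theorem}\label{t1}
Assume \eqref{H} and let $0<m\le\min\{\int f,\int g\}$. Then $Du:\ol U\to\ol V$ is a homeomorphism with inverse $Dv$. Neither free boundary has nontransverse intersection points, and $\p U$, $\p V$ are Lipschitz.
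\end{theorem}

\begin{theorem}\label{t2}
Assume in addition that $f\in C(\ol\Om)$ and $g\in C(\ol{\Om^*})$. Then for all $p<\infty$ and $\eps\in(0,1)$,
\[
u\in W^{2,p}(U)\cap C^{1,1-\eps}(\ol U),\qquad v\in W^{2,p}(V)\cap C^{1,1-\eps}(\ol V),
\]
and $\ol\F$, $\ol{\F^*}$ are contained in $C^{1,1-\eps}$ hypersurfaces. If $f,g$ are Dini continuous, then $Du$ and $Dv$ have modulus of continuity $Cr\exp\big(C\sqrt{|\log r|}\big)$.
\end{theorem}

Our second aim is to close the gap between $C^{1,1-\eps}$ and $C^{1,1}$ left in \cite{CLX}. Let $\nu_\Om$ be the inner unit normal of $\p\Om$, and set
\[
E=\ol\F\cap\p\Om,\qquad \vartheta=|\nu_\F-\nu_\Om|\quad\text{on }E.
\]

\begin{theorem}\label{t3}
Assume \eqref{H} and $m=\int g<\int f$. Suppose that $\p\Om,\p\Om^*\in C^{1,\alpha}$, $f\in C^\alpha(\ol\Om)$ and $g\in C^\alpha(\ol{\Om^*})$, where $0<\alpha<1$. Then $E\neq\emptyset$, $u\in C^{2,\alpha}_{loc}(\ol U\setminus E)$, and $\F$ is locally $C^{2,\alpha}$. If $x\in\ol U\setminus E$ and $\bar x$ is a point of $E$ nearest to $x$, then
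\begin{equation}\label{sharp}
\|D^2u(x)\|\approx\|(D^2u(x))^{-1}\|\approx1+\vartheta(\bar x)\log_+\frac1{|x-\bar x|},
\end{equation}
with constants independent of $x$. For $x\in\F$ these quantities are also comparable to $1+|\mathrm{II}(x)|$, where $\mathrm{II}$ is the second fundamental form of $\F$.

In particular, $Du$, $Dv$ and $\nu_\F$ have modulus of continuity $Cr(1+|\log r|)$, and $e^{c\|D^2u\|}\in L^1(U)$ for some $c>0$.
\end{theorem}

The logarithm is present in the simplest geometry, however smooth the data are.

\begin{corollary}\label{cor}
If $\Om$ is a ball in Theorem \ref{t3}, then $\|D^2u\|$ and $|\mathrm{II}|$ are comparable to $|\log\dist(\cdot,E)|$ near $E$. Thus the free boundary is not $C^{1,1}$ up to any point of $E$.
\end{corollary}

\begin{remark}
The proof of Theorem \ref{t2} rests on the monotonicity formula of Collins and Tong \cite{CT}. That continuous densities produce errors which are small on average over scales was observed in \cite{CLiW}. We add two ingredients. First, moving the centre by $O(h)$ makes the relevant sets of height $h$ star-shaped, in spite of the free boundaries. Second, a weighted version of the formula bounds the widths of these sets directly, so that no blow-up or dimension reduction is needed. The case $m=\int f=\int g$ gives a short proof of the theorem of \cite{CLiW}. We are not aware of an earlier proof of the modulus in Theorem \ref{t2}, even in that case.
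\end{remark}

\begin{remark}
For convex domains, obstructions to $C^{1,1}$ regularity in terms of tangent cones are given in \cite{CT} and by Collins, Firester and Tong \cite{CFT}. The fact that no homogeneous solution maps a proper wedge onto a half-space is an instance of their splitting theorem; we include a direct proof. The new point in Theorem \ref{t3} is the rate. We obtain it by an improvement of flatness in the style of Savin \cite{S1} and De Silva \cite{DS}, with a corrector of the form $\operatorname{Re}(\zeta^2\log\zeta)$. Correctors of this kind were used for the unstable obstacle problem in \cite{ASW}. We do not claim Theorem \ref{t3} when both free boundaries are present.
\end{remark}

Section \ref{S2} collects the background, and Theorem \ref{t1} is proved in Section \ref{S3}. Sections \ref{S4} and \ref{S5} contain the two estimates of Theorem \ref{t2}. In Section \ref{S6} we find a quadratic blow-up at every boundary point, and in Section \ref{S7} we prove Theorem \ref{t3}. The last section proves Corollary \ref{cor}.

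\section{Preliminaries}\label{S2}

Constants $c,C>0$ may depend on the data and on the fixed solution, but never on the base point or the scale. We write $a\approx b$ for $ca\le b\le Ca$.

\subsection{Potential functions}
We use only the following description of the solution. The functions $u,v$ are convex and Lipschitz on $\R^n$, the sets $U,V$ are given by \eqref{UV},
\begin{equation}\label{dual}
u(x)=\max_{y\in\ol V}\{x\cdot y-v(y)\},\qquad v(y)=\max_{x\in\ol U}\{x\cdot y-u(x)\},
\end{equation}
and $\gamma$ has marginals $f\chi_U$, $g\chi_V$ and is concentrated on the compact set
\[
\Gamma=\{(x,y)\in\ol U\times\ol V: u(x)+v(y)=x\cdot y\}.
\]
Note that $\Gamma$ projects onto $\ol U$ and onto $\ol V$. Put $w=u-\frac12|x|^2$ and $w^*=v-\frac12|y|^2+L$. Then
\begin{equation}\label{ww}
w(x)+w^*(y)+\tfrac12|x-y|^2\ge L\quad\text{on }\ol U\times\ol V,\quad\text{with equality on }\Gamma.
\end{equation}
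Fix a unit vector $e_0$ with $(y-x)\cdot e_0\ge d$ on $\Om\times\Om^*$. By \eqref{dual}, $w$ is strictly increasing along $e_0$ in $\Om$, so $\F=\Om\cap\{w=0\}$.

We recall how this description follows from the construction in \cite{CM}. Add an isolated point $\infty$ to $\ol\Om$ and to $\ol{\Om^*}$, with masses $\int g-m$ and $\int f-m$ respectively, and extend the cost $\frac12|x-y|^2$ by zero. Every coupling gives mass at least $m$ to $\ol\Om\times\ol{\Om^*}$, so $\gamma$ extends to an optimal coupling. Let $\psi,\psi^*$ be continuous Kantorovich potentials, and put
\[
W=-\psi-\psi^*(\infty),\qquad W^*=-\psi^*-\psi(\infty),\qquad L=-\psi(\infty)-\psi^*(\infty).
\]
Then $W,W^*$ are nonnegative and vanish on the untransported mass. Moreover $W(x)+W^*(y)+\frac12|x-y|^2\ge L$, with equality on $\spt\gamma$. Let $X_0,Y_0$ be the projections of $\spt\gamma$. Define
\[
w(x)=\max_{y\in Y_0}\{L-W^*(y)-\tfrac12|x-y|^2\},
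\]
and define $w^*$ symmetrically. Then $w\le W$ on $\ol\Om$, with equality on $X_0$, and $\Om\cap\{w=0\}$ is null by monotonicity along $e_0$. Hence the first marginal of $\gamma$ is $f\chi_{\{w>0\}}$, and $X_0=\ol U$. The same holds for $w^*$, and \eqref{dual} follows.

Any convex solution $u$ of \eqref{mao} fits this description too. Define $v$ by the second formula in \eqref{dual}, take $L$ so large that $V=\Om^*$, and redefine $u$ by the first formula. This leaves $u$ unchanged on $\ol U$ and does not increase it elsewhere.

\subsection{The interior ball property}
For $(x_0,y_0)\in\Gamma$, the functions
\[
u_0(x)=u(x)-u(x_0)-y_0\cdot(x-x_0),\qquad v_0(y)=v(y)-v(y_0)-x_0\cdot(y-y_0)
\]
are nonnegative. Let $R^2=|x_0-y_0|^2+2w(x_0)$ and $q(x)=|x-y_0|^2-R^2$. Then $q(x_0)\le0$ and $2w=2u_0-q$. This gives the interior ball property of \cite{CM} in the form
\begin{equation}\label{K}
U=\{x\in\Om:2u_0>q\}\supset K:=\Om\cap B_R(y_0).
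\end{equation}
Likewise $V\supset K^*:=\Om^*\cap B_{R^*}(x_0)$, where $(R^*)^2=|x_0-y_0|^2+2w^*(y_0)$.

To \emph{normalise at} $(x_0,y_0)$ means to use $x-x_0$ and $y-y_0$ as coordinates and to write $u,v$ for $u_0,v_0$. This preserves \eqref{dual}, \eqref{K} and the definition of $\Gamma$.

We also use the following elementary fact. If a convex set $G$ contains $B_r(b)$, then
\begin{equation}\label{shrink}
\dist(x,G)\le s\quad\Longrightarrow\quad b+t(x-b)\in\ol G\quad\text{for }0\le t\le\frac r{r+s}.
\end{equation}

\subsection{Sub-level sets and interior estimates}
We need two results of Caffarelli.

\begin{lemma}[\cite{C92,C96}]\label{centred}
Let $\varphi:\R^n\to\R$ be convex, with no line in its graph. For $x_1\in\R^n$ and $h>0$, there is an affine function $\ell$ with $\ell(x_1)=\varphi(x_1)+h$ such that $\{\varphi<\ell\}$ is bounded and has barycentre $x_1$.
\end{lemma}

\begin{theorem}[\cite{C90,C91}; see also \cite{F2}]\label{int}
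Let $B_1\subset S\subset B_n$ be convex. Let $\varphi$ be a convex Alexandrov solution of $\det D^2\varphi=F$ in $S$, with $\varphi=0$ on $\p S$ and $\lambda_0^{-1}\le F\le\lambda_0$. On $\{\varphi\le t\min\varphi\}$, $0<t<1$, the $C^{1,\beta}$ norm of $\varphi$ is bounded in terms of $n,\lambda_0,t$, for some $\beta(n,\lambda_0)>0$. The $W^{2,p}$ norm is bounded in terms of these, $p$ and a modulus of continuity of $F$. The $C^{2,\alpha}$ norm is bounded in terms of $n,\lambda_0,t,\alpha$ and $\|F\|_{C^\alpha}$.
\end{theorem}

\begin{remark}\label{rint}
Suppose that $|\varphi-\frac12|y|^2|\le\eps$ in $B_1$ and $\det D^2\varphi=g_1(y)/f_1(D\varphi)$, where $f_1,g_1$ are $\eps$-close to $1$ in $C^\alpha$. For small $\eps$, Theorem \ref{int} gives successively interior $C^{1,\beta}$, $C^{2,\alpha\beta}$ and $C^{2,\alpha}$ bounds. Thus $\|\varphi\|_{C^{2,\alpha}(B_{1/2})}\le C$. By interpolation, $D^2\varphi\to I$ uniformly in $B_{1/2}$ as $\eps\to0$.
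\end{remark}

\section{Transversality and strict convexity}\label{S3}

In this section we assume only \eqref{H}. The volume comparison in the next proof is taken from \cite[Section 3]{CLX}.

\begin{lemma}\label{trans}
There are $\rho,C_0>0$ such that, for every $(x_0,y_0)\in\Gamma$, the sets $K,K^*$ contain balls $B_\rho(a)$, $B_\rho(a^*)$. Moreover $x_0\in\ol K$, $y_0\in\ol{K^*}$, $q(a)\le-\rho^2$, and
\begin{equation}\label{near}
\dist(x,K)\le C_0u_0(x)\ \text{ on }\ol U,\qquad\dist(y,K^*)\le C_0v_0(y)\ \text{ on }\ol V.
\end{equation}
\end{lemma}

\begin{proof}
If two open convex sets meet, the closure of their intersection is the intersection of their closures. So $x_0\in\ol K$ whenever $K\ne\emptyset$, and similarly for $K^*$.

Suppose $K=\emptyset$. Then $w(x_0)=0$ and $x_0$ is the point of $\ol\Om$ nearest to $y_0$. Thus $(x-x_0)\cdot(y_0-x_0)<0$ in $\Om$. If also $K^*=\emptyset$, then $w^*(y_0)=0$ and $(y-y_0)\cdot(y_0-x_0)>0$ in $\Om^*$. It follows that $|x-y|^2>|x_0-y_0|^2=2L$ on $\Om\times\Om^*$. This contradicts \eqref{ww}, since $\Gamma$ meets $U\times V$. Hence $K^*\neq\emptyset$, and $|V\cap B_r(y_0)|\ge cr^n$ for small $r$.

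Let $(x,y)\in\Gamma$ with $|y-y_0|<r$. Comparing \eqref{ww} at $(x,y)$ and at $(x_0,y)$ gives $|x-y|\le|x_0-y|$. Therefore
\[
|x-x_0|^2+2|(x-x_0)\cdot(y_0-x_0)|\le2r|x-x_0|.
\]
Such points $x$ lie in $\ol B_{2r}(x_0)$ and in a slab of width $Cr^2$. The mass balance gives $r^n\le Cr^{n+1}$, a contradiction.

So $K$, and by symmetry $K^*$, is never empty. Compactness of $\Gamma$ gives a uniform $\rho$. Since $|a-y_0|\le R-\rho$, we have $q(a)\le-\rho^2$. Finally, if $x\in\ol U$ then $q(x)\le2u_0(x)$. By convexity of $q$, the point $(1-t)x+ta$ lies in $\ol K$ for $t=2u_0(x)/(2u_0(x)+\rho^2)$. This proves \eqref{near}.
\end{proof}

We now adapt Caffarelli's strict convexity argument \cite{C92}, with \eqref{near} in place of the convexity of $U$ and $V$. For a set $Z$ we write $Z^\circ=\{y:x\cdot y\le1\ \forall x\in Z\}$.

\begin{lemma}\label{strict}
For every $y_0\in\ol V$, the set $\Sigma=\{x:(x,y_0)\in\Gamma\}$ is a single point, and $\p v(y_0)=\Sigma$.
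\end{lemma}

\begin{proof}
\emph{Step 1: an exposed point.} Take $x_0\in\Sigma$ and let $\hat\Sigma=\{x\in\R^n:u_0(x)=0\}$. By \eqref{near}, $\Sigma=\hat\Sigma\cap\ol U=\hat\Sigma\cap\ol K$ is convex. So $\p v(y_0)=\Sigma$ by \eqref{dual}.

For $x\in\hat\Sigma$ and $y\in\ol V$, \eqref{dual} gives $v(y)\ge v(y_0)+x\cdot(y-y_0)$. Take $y=y_0+te$ with $e\in K^*-y_0$ and let $t\downarrow0$. We get $x\cdot e\le\max_{z\in\Sigma}z\cdot e$. Thus the support functions of $\hat\Sigma$ and $\Sigma$ agree on the open set $K^*-y_0$. Choose $e$ in this set at which they are differentiable. Then $x\cdot e$ has a unique maximum point on $\hat\Sigma$, and this point lies in $\Sigma$. We take it as $x_0$ and normalise at $(x_0,y_0)$, so that
\begin{equation}\label{exposed}
x\cdot e<0\quad\text{on }\hat\Sigma\setminus\{0\}.
\end{equation}

\emph{Step 2: small centred sets.} Suppose there is $z\in\Sigma\setminus\{0\}$. Fix $0<r<|z|$ with $2(n+1)C_0r<1$. Let $x_1=\delta z$, with $\delta>0$ small. Since $V$ is open, the graph of $u$ contains no line. Let $Z=\{u<\ell\}$ be given by Lemma \ref{centred}, so $\ell(x_1)=h$. As $x_1$ is the barycentre, $x_1-\frac1n(Z-x_1)\subset Z$. Since $\ell>0$ on $Z$, this implies
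\begin{equation}\label{ell}
0\le u<\ell\le(n+1)h\quad\text{in }Z.
\end{equation}

We claim that, for a suitable fixed $\delta$, $Z\subset B_r$ for all small $h$. Otherwise, letting $h\to0$ in \eqref{ell}, we find $x\in\hat\Sigma\cap\p B_r$ with $x_1-\frac1n(x-x_1)\in\hat\Sigma$. By \eqref{exposed}, $x\cdot e\ge(n+1)\delta z\cdot e$. This is impossible for small $\delta$, because $x\cdot e$ has a negative maximum on $\hat\Sigma\cap\p B_r$.

In particular $z\notin Z$, so $\ell(z)\le0$. Hence $\ell(0)>h$ and $0\in Z$.

\emph{Step 3: a lower bound for $|Z\cap U|$.} Let $p=D\ell$ and $y\in p+hZ^\circ$. On $\p Z$ we have $u(x)-x\cdot y\ge\ell(0)-h>0$. So the convex set $\{x:u(x)\le x\cdot y\}$, which contains $0$, lies in $Z$. Consequently the Legendre transform of $u$ satisfies
\[
u^*(y)\le\sup_{x\in Z}x\cdot y\le h+\sup_Z\ell-\ell(0)\le(n+1)h.
\]
By \eqref{dual}, $u^*$ is the largest closed convex function lying below $v$ on $\ol V$. So \eqref{near} gives $\dist(\cdot,K^*)\le C_0u^*$ on $\R^n$. Thus $p+hZ^\circ$ lies within distance $(n+1)C_0h<h/(2r)$ of the convex set $K^*$. On the other hand, $p+hZ^\circ$ contains the $h/(2r)$-neighbourhood of $P:=p+\frac h2Z^\circ$. It follows by separation that $P\subset K^*\subset V$.

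If $(x,y)\in\Gamma$ and $y\in P$, then $u(x)\le x\cdot y$, so $x\in Z$. The mass balance yields
\begin{equation}\label{low}
h^n|Z^\circ|\le C|Z\cap U|.
\end{equation}

\emph{Step 4: an upper bound.} Write $Z_t=x_1+t(Z-x_1)$. Since $u$ is Lipschitz and $p\in K^*$ is bounded, $Z\supset B_{ch}(x_1)$. Since $x_1\in\ol K$ and $K\supset B_\rho(a)$, the set $K\cap Z_{1/2}$ contains a ball $B_{ch}(b)$. By \eqref{near} and \eqref{ell}, $Z\cap U$ lies within distance $Ch$ of $K$. So by \eqref{shrink}, a homothety with centre $b$ and a fixed ratio $t\le\frac12$ maps $Z\cap U$ into $\ol K\cap Z_{3/4}$. Also, \eqref{ell} gives $\p u(Z_{3/4})\subset4(n+1)h(Z-x_1)^\circ$. Using John's lemma, we obtain
\[
|Z\cap U|\le C|K\cap Z_{3/4}|\le C|\p u(Z_{3/4})|\le Ch^n/|Z|.
\]
Together with \eqref{low}, this gives $|Z||Z^\circ|\le C$ for all small $h$.

Now fix $t>0$. By \eqref{exposed}, $u(-tx_1)>0$, so $-tx_1\notin Z$ for small $h$. Hence there is $\xi\in Z^\circ$ with $|\xi\cdot x_1|\ge1/t$. Make a linear change of variables so that $Z\subset B_1$ and $|Z|\ge c(n)$. Then $Z^\circ$ contains $B_1$ and a point of norm at least $1/t$. The product $|Z||Z^\circ|$ is unchanged, and so is at least $c/t$. For small $t$ this is a contradiction.
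\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Lemma \ref{strict} and its counterpart for $u$, the functions $u,v$ are differentiable at every point of $\ol U,\ol V$ respectively. The compact set $\Gamma$ is the graph of the bijection $Du:\ol U\to\ol V$, which is therefore a homeomorphism with inverse $Dv$.

Let $x_0\in\p U$ and $y_0=Du(x_0)$. If $w(x_0)>0$, then $U=\Om$ near $x_0$. If $w(x_0)=0$, then $R=|x_0-y_0|$, and every $\xi\in B_{\rho/2}(a)-x_0$ satisfies $\xi\cdot(y_0-x_0)\ge d\rho/2$. In particular $x_0\notin\p_{nt}\Om$. By upper semicontinuity of $\p u$, the function $w$ is strictly increasing near $x_0$ in all these directions, which also point into $\Om$. So $U$ is a Lipschitz epigraph near $x_0$. The same argument applies to $V$.
\end{proof}

By invariance of domain, $Du$ maps $U$ onto $V$ and $\p U$ onto $\p V$. Moreover, $u$ is a strictly convex Alexandrov solution of $\det D^2u=f/g(Du)$ in $U$, and similarly for $v$.

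\section{$C^{1,1-\eps}$ estimate}\label{S4}

Let $f,g$ be continuous, with a common modulus $\omega_0$. By Theorem \ref{int}, $u\in W^{2,p}_{loc}(U)$ and $v\in W^{2,p}_{loc}(V)$. Since $Du,Dv$ preserve null sets, $D^2v(Du)=(D^2u)^{-1}$ a.e. in $U$.

We normalise at an arbitrary pair in $\Gamma$. We write $y=Du(x)$, so that $x\cdot y=u(x)+v(y)$, and $d\mu=f\chi_Udx$. Every statement below has a counterpart for $v$.

\subsection{Sub-level sets}
Let $\varrho(h)$ be the supremum of $|x|+|y|$ over all base pairs and all $(x,y)\in\Gamma$ with $\min\{u(x),v(y)\}\le h$. By Theorem \ref{t1} and compactness, $\varrho(h)\to0$ as $h\to0$. With a large constant $C_1$, put
\[
\omega=\omega(h)=h+\varrho(C_1h)+\omega_0(\varrho(C_1h)).
\]
From now on $0<h\le h_0$, where $h_0$ is small and independent of the base pair. For a unit vector $e$, set
\[
S_h=U\cap\{u<h\},\qquad K_h=K\cap\{u<h\},\qquad W_e(h)=\sup_{K_h}|x\cdot e|.
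\]
The set $K_h$ is convex and $0\in\ol{K_h}$. The shifted centres are $a_h=5\rho^{-2}ha$ and $a^*_h=5\rho^{-2}ha^*$.

\begin{lemma}\label{sec}
We have $a_h\in K_h$, and $x\cdot y<h/2$ on $\frac14K_h$. Moreover,
\[
h\le C\omega W_e(h),\qquad\sup_{S_{2h}}|x\cdot e|\le CW_e(h),\qquad|S_{2h}|\le C|K_h|\le Ch^{n/2}.
\]
\end{lemma}

\begin{proof}
If $x\in K$ and $u(x)=h$, then $h\le x\cdot y\le|x|\varrho(h)$. Hence $K\cap B_{h/\varrho(h)}\subset K_h$. This gives the first inequality. It also gives $2a_h\in K_h$, so $u(a_h)<h/2$. If $x\in\frac14K_h$, then $x\cdot y\le u(2x)<h/2$ by convexity.

The set $K$ contains $B_{5h/\rho}(a_h)$. By \eqref{near} and \eqref{shrink}, a homothety with centre $a_h$ and a fixed ratio $t\le\frac14$ maps $S_{2h}$ into $\ol K$, and $u<h$ on the image. This gives the two bounds for $S_{2h}$.

Finally, let $b+\mathcal E\subset K_h$ be the John ellipsoid, with $\mathcal E$ centred at $0$. Since $0\le u<h$ there, $Du(b+\frac12\mathcal E)\subset2h\mathcal E^\circ$. The mass balance gives $|\mathcal E|\le Ch^n/|\mathcal E|$.
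\end{proof}

For $x\in\ol U$ put
\[
X=x-a_h,\qquad Y=y-a_h^*,\qquad s=\frac{X\cdot Y}h,\qquad s_0=\frac{x\cdot y}h.
\]
Then $|s-s_0|\le C(|x|+|y|+h)\le C$. Where $\min\{s,s_0\}<1$ we thus have $u(x)\le C_1h$, and consequently
\begin{equation}\label{ss}
|x|+|y|\le\varrho(C_1h),\qquad|s-s_0|\le C\omega,\qquad u(x)+v(y)<2h.
\end{equation}

\begin{lemma}\label{star}
The set $\{x\in U:s<1\}$ is star-shaped about $a_h$, and its image under $Du$ is star-shaped about $a_h^*$.
\end{lemma}

\begin{proof}
Start at $x\in U$ with $s(x)<1$ and move towards $a_h$. The segment lies in $\Om$. As long as it stays in $\ol U$, monotonicity of $Du$ gives $s\le\max\{s(x),0\}<1$. Suppose that it first leaves $U$ at $z$. Then $q(z)=2u(z)\ge0$ and $D(2u-q)(z)\cdot(a_h-z)\le0$. However, convexity of $q$, with $q(0)\le0$ and $q(a)\le-\rho^2$, gives
\[
Dq(z)\cdot(a_h-z)\le q(a_h)\le-5h.
\]
By \eqref{ss} we also have
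\[
Du(z)\cdot(a_h-z)=-hs(z)-a_h^*\cdot(z-a_h)\ge-2h.
\]
So $D(2u-q)(z)\cdot(a_h-z)\ge h$, a contradiction. The second assertion is symmetric.
\end{proof}

\subsection{Two differential inequalities}
Let $\phi(t)=(1-t)_+^2$, and define a.e.
\[
A=h^{-1}X\cdot D^2u\,X,\qquad A^*=h^{-1}Y\cdot(D^2u)^{-1}Y.
\]
Since $AA^*\ge s^2$, we have $A+A^*-2s\ge(A-s)^2/A$. For $k=0,1$ set
\[
I_k(h)=\int|x\cdot e|^k\phi(s_0)\,d\mu,\qquad\D(h)=\frac1{I_0(h)}\int|\phi'(s)|(A+A^*-2s)\,d\mu\ge0.
\]
The average of $|x\cdot e|$ over a convex body is comparable to its supremum. So Lemma \ref{sec} gives
\begin{equation}\label{Ik}
I_k(h)\approx W_e(h)^k|K_h|.
\end{equation}
The first inequality below is a version of the Collins--Tong formula \cite{CT}.

\begin{proposition}\label{mono}
For $0<h\le h_0$,
\begin{equation}\label{ode}
\frac{hI_0'}{I_0}\le\frac n2-\frac\D4+C\omega,\qquad\frac{hI_1'}{I_1}\le\frac{n+1}2+C\sqrt\D+C\omega,
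\end{equation}
and
\begin{equation}\label{defect}
\int|\phi'(s)||A-s|\,d\mu\le CI_0\sqrt\D.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{star}, each ray $x=a_h+t\xi$ meets $\{x\in U:s<1\}$ in an interval $0\le t<t_\xi$. For a.e. $\xi$, the function $s$ is locally absolutely continuous on $(0,t_\xi)$, with $t\,ds/dt=A+s$. The integral of $\frac d{dt}(t^{n+k}\phi(s))$ over this interval is nonnegative. Multiplying by $|\xi\cdot e|^k$ and integrating over the unit sphere, we obtain
\begin{equation}\label{ray}
\int_U|X\cdot e|^k|\phi'(s)|A\,dx\le\int_U|X\cdot e|^k\big((n+k)\phi(s)-s|\phi'(s)|\big)\,dx.
\end{equation}

By \eqref{ss}, all integrands are supported in $S_{2h}$, where $f=f(0)(1+O(\omega))$. The integrand on the left is nonnegative, and the right-hand side is at most $CI_k$. So we may replace $dx$ by $d\mu$ at the cost of an error $C\omega I_k$. In particular $\int|\phi'(s)|A\,d\mu\le CI_0$, and \eqref{defect} follows from the Cauchy--Schwarz inequality.

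In the terms not containing $A$, we may also replace $s$ by $s_0$ and $X$ by $x$ with the same error. This follows from \eqref{ss} and $|a_h|\le C\omega W_e(h)$. Since $hI_k'=\int|x\cdot e|^ks_0|\phi'(s_0)|\,d\mu$, we deduce from \eqref{ray} that
\begin{equation}\label{main}
\int|X\cdot e|^k|\phi'(s)|(A-s)\,d\mu\le(n+k)I_k-2hI_k'+C\omega I_k.
\end{equation}
For $k=0$, the same argument in $V$, pulled back by $Du$, gives \eqref{main} with $A^*$ in place of $A$. The sum of the two is the first inequality in \eqref{ode}. For $k=1$, the left-hand side of \eqref{main} is at least $-CI_1\sqrt\D$, by \eqref{defect}, \eqref{Ik} and Lemma \ref{sec}. This gives the second inequality.
\end{proof}

\subsection{The shape of sub-level sets}
Put
\[
T=\log\frac{h_0}h,\qquad\Theta=\int_h^{h_0}\omega(t)\frac{dt}t,\qquad\Lambda(h)=C\exp\big(C\sqrt{T(1+\Theta)}\big),
\]
where $C$ may increase from line to line. We have $\Theta\le T$, and $\Theta=o(T)$ as $h\to0$. Therefore $\Lambda(h)\le C_\eps h^{-\eps}$ for every $\eps>0$.

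We know that $I_k(h_0)\ge c$ and $I_0(h)\le Ch^{n/2}$. Integrating the first inequality in \eqref{ode} gives
\begin{equation}\label{intD}
\int_h^{h_0}\D(t)\frac{dt}t\le C(1+\Theta),\qquad I_0(h)\ge ce^{-C\Theta}h^{n/2}.
\end{equation}
Integrating the second one and using the Cauchy--Schwarz inequality gives $I_1(h)\ge h^{(n+1)/2}/\Lambda(h)$. By \eqref{Ik}, $W_e(h)\ge h^{1/2}/\Lambda(h)$ for every $e$.

As $0\in\ol{K_h}$, this bounds every width of $K_h$ from below. Since $|K_h|\le Ch^{n/2}$, we conclude that
\begin{equation}\label{axes}
\text{the semi-axes of the John ellipsoid of $K_h$ lie in }[h^{1/2}/\Lambda(h),\,h^{1/2}\Lambda(h)].
\end{equation}
By Lemma \ref{sec}, $S_{2h}\subset B_{h^{1/2}\Lambda(h)}$. The same holds for $v$.

Let $x\in\ol U\setminus\{0\}$ be small, and take $h=x\cdot y>0$. Then $|x|,|y|\le h^{1/2}\Lambda(h)$ and $h\le|x||y|$. Therefore
\begin{equation}\label{modulus}
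|y|\le\Lambda(h)^2|x|,\qquad h\ge c|x|^3.
\end{equation}
We have proved that, uniformly in the base pair,
\begin{equation}\label{c11}
|Du(x)|\le C_\eps|x|^{1-\eps},\qquad c_\eps|x|^{2+\eps}\le u(x)\le x\cdot y\le C_\eps|x|^{2-\eps}\qquad\text{on }\ol U.
\end{equation}

Suppose now that $\omega_0$ is a Dini modulus. By \eqref{c11} and its counterpart, $\varrho(h)\le Ch^{1/3}$, so $\Theta$ is bounded. Then \eqref{modulus} is the modulus of continuity claimed in Theorem \ref{t2}. Furthermore, \eqref{intD} gives
\begin{equation}\label{dini}
\int_0^{h_0}\D(t)\frac{dt}t\le C,\qquad|K_h|\approx h^{n/2}.
\end{equation}
Integrating the second inequality in \eqref{ode} from $h$ to $th\le h_0$, we now get
\[
W_e(th)\le Ct^{1/2}e^{C\sqrt{\log t}}\,W_e(h).
\]
By Lemma \ref{sec}, and since $U$ is bounded and $W_e(h_0)\ge c$, it follows that
\begin{equation}\label{growth}
\sup_{S_{th}}|x\cdot e|\le Ct^{2/3}W_e(h)\qquad\text{for all }t\ge1\text{ and all }e.
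\end{equation}

\section{$W^{2,p}$ estimate}\label{S5}

\begin{proof}[Proof of Theorem \ref{t2}]
By \eqref{c11}, $u\in C^{1,1-\eps}(\ol U)$. By \eqref{c11} and Whitney's theorem, $(w,Dw)$ extends from $\ol U$ to a $C^{1,1-\eps}$ function on $\R^n$. On $\ol\F$ we have $w=0$ and $|Dw|\ge d$. This proves the assertion on the free boundary. The Dini case was treated above.

The Sobolev estimate follows by a covering argument, as in \cite{S2,CLW}. Let $x_0\in U$ and $\delta=\dist(x_0,\p U)$, and normalise at $x_0$. By \eqref{c11}, there are $h=c\delta^{2+\eps}$ and $r=c'\delta^{1+2\eps}$ such that
\[
B_r\subset S_{h/2}\subset S_h\subset B_{\delta/2}.
\]
Thus $S_h$ is a convex interior sub-level set, and $|S_h|\approx h^{n/2}$. The linear part of the affine map normalising $S_h$ has norm at most $C/r$, and its inverse has norm at most $C$. So the rescaled right-hand side has a fixed modulus of continuity, and Theorem \ref{int} gives
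\[
\frac1{|B_r|}\int_{B_r(x_0)}\|D^2u\|^p\le C\Big(\frac\delta r\Big)^n\Big(\frac h{r^2}\Big)^p\le C\delta^{-(2n+3p)\eps}.
\]
The radii attached to the points of $B_r(x_0)$ are comparable to $r$. Integrating in $x_0$ and using Fubini's theorem, we find
\[
\int_U\|D^2u\|^p\le C\int_U\dist(x,\p U)^{-(2n+3p)\eps}\,dx.
\]
As $\p U$ is Lipschitz, this is finite when $(2n+3p)\eps<1$. The same proof applies to $v$.
\end{proof}

\section{Obliqueness and blow-up at boundary points}\label{S6}

From now on the hypotheses of Theorem \ref{t3} are in force. Thus $V=\Om^*$, and we enlarge $L$ so that $K^*=\Om^*$ for every base pair. Since $\emptyset\ne U\ne\Om$, the $C^1$ hypersurface $\F$ is not empty. It is not compact, because $\nu_\F\cdot e_0>0$ everywhere on it. Hence $E\neq\emptyset$.

\subsection{Frames}
Let $x_0\in\p U$ and $y_0=Du(x_0)$, and let $\nu^*$ be the inner unit normal of $V$ at $y_0$. If $x_0\in E$, put $\nu_1=\nu_\Om(x_0)$ and $\nu_2=\nu_\F(x_0)$. Otherwise, let $\nu_1=\nu_2$ be the inner unit normal of $U$ at $x_0$.

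A \emph{frame} at $x_0$ is a pair $(r,N)$ with $r>0$ and $N\in GL(n)$. It defines
\[
\tilde x=r^{-1}N^t(x-x_0),\quad\tilde y=r^{-1}N^{-1}(y-y_0),\quad\tilde u(\tilde x)=r^{-2}u_0(x),\quad\tilde v(\tilde y)=r^{-2}v_0(y).
\]
Then $D^2u=ND^2\tilde u\,N^t$. Rescaled sets carry a tilde, and we usually drop the tilde on the variables. The rescaled unit normals $\tilde\nu_i$ and $\tilde\nu^*$ are positive multiples of $N^{-1}\nu_i$ and $N^t\nu^*$. Put
\[
|N|_*=\max\{\|N\|,\|N^{-1}\|\},\qquad\delta=r^\alpha|N|_*^3,\qquad F_0=(\det N)^2g(y_0)/f(x_0).
\]
We only consider frames with small $\delta$. The rescaled equation is
\begin{equation}\label{eq}
\det D^2\tilde v=F_0\,\frac{\tilde g}{\tilde f(D\tilde v)}\ \text{ in }\tilde V,\qquad\tilde f(0)=\tilde g(0)=1,\qquad[\tilde f]_{\alpha}+[\tilde g]_{\alpha}\le C\delta.
\end{equation}

Consider a $C^{1,\alpha}$ function which vanishes at the base point and has gradient of length at least $c$ there. If we rescale it and divide by the length of its gradient at $0$, its $C^{1,\alpha}$ seminorm becomes at most $C\delta$. This applies to defining functions of $\Om$ and $\Om^*$ and, by \eqref{c11}, to $w|_{\ol U}$. Hence, in any fixed ball $B_R$, $\p\tilde V$ is a graph over its tangent plane at $0$ with $C^1$ norm at most $C_R\delta$, and
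\begin{equation}\label{in}
\min_i\tilde\nu_i\cdot x\ge-C_R\delta\quad\text{on }\ol{\tilde U}\cap B_R.
\end{equation}

\begin{definition}
A frame is \emph{admissible} if either $x_0\in E$ or $Du(E)$ does not meet $\{|\tilde y|<1\}$. It is \emph{$\eps$-flat} if it is admissible and each of
\[
\delta,\quad|F_0-1|,\quad|\tilde\nu_1-e_n|,\quad|\tilde\nu_2-e_n|,\quad|\tilde\nu^*-e_n|,\quad\sup_{\tilde V\cap B_1}|D\tilde v(y)-y|
\]
is at most $\eps$.
\end{definition}

Suppose the frame is admissible and $x_0\notin E$. The connected set $D\tilde v(\p\tilde V\cap B_1)$ avoids $\tilde E$, so it lies entirely in the free boundary or entirely in the fixed boundary. If $x_0\in E$, both defining functions are available, and one of them vanishes at each point of $\p U$. So in every admissible frame,
\begin{equation}\label{on}
\big|\min_i\tilde\nu_i\cdot x\big|\le C\delta\quad\text{on }D\tilde v(\p\tilde V\cap B_1)\cap B_2.
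\end{equation}
The same observation and the H\"older bounds above allow us to move the base point.

\begin{remark}\label{move}
Let $(r,N)$ be $\eps$-flat at $x_0$. Let $x_1\in\p U$ correspond to a point of $\p\tilde V\cap B_{1/2}$, and let $0<t\le\frac12$. If the frame $(tr,N)$ at $x_1$ is admissible, then it is $C\eps/t$-flat.
\end{remark}

\begin{lemma}\label{grad}
Consider a sequence of frames in which $\delta\to0$, the three rescaled normals tend to $e_n$, and $\sup_{\tilde V\cap B_1}|\tilde v-\frac12|y|^2|\to0$. Then $\sup_{\tilde V\cap B_{7/8}}|D\tilde v(y)-y|\to0$.
\end{lemma}

\begin{proof}
Suppose not. Since $D\tilde v$ is continuous and vanishes at $0$, along a subsequence there are $y_j\in\tilde V_j\cap B_{7/8}$ with $|D\tilde v_j(y_j)-y_j|=c\in(0,1)$. We may assume $y_j\to y$ and $D\tilde v_j(y_j)\to x$. Then $\frac12|z|^2\ge\frac12|y|^2+x\cdot(z-y)$ for all $z\in B_1^+=B_1\cap\{z_n>0\}$. So $x=y-te_n$ with $t\ge0$, and $t=0$ if $y_n>0$. If $y_n=0$, then $t=0$ because $x_n\ge0$ by \eqref{in}. This contradicts $|x-y|=c$.
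\end{proof}

\subsection{The blow-up}

\begin{proposition}\label{blow}
For every $x_0\in\p U$ and $\eps>0$, there is an $\eps$-flat frame at $x_0$. In particular, $\nu_1\cdot\nu^*>0$ and $\nu_2\cdot\nu^*>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} By \eqref{dini}, there are $h_j\to0$ such that $\D(2^ih_j)\to0$ for every fixed $i\ge0$. Take $r_j=h_j^{1/2}$. Since $|K_h|\approx h^{n/2}$, we can choose $N_j$ with $F_0=1$ so that the rescaled $K_{h_j}$ lies in $B_C$ and contains a ball of radius $c$. By \eqref{axes}, $\delta_j\to0$. Hence $r_j\|N_j\|\to0$, and the frames are eventually admissible.

Pass to a subsequence so that $\tilde\nu_i\to n_i$ and $\tilde\nu^*\to n^*$, and put
\[
\cC=\{n_1\cdot x>0,\ n_2\cdot x>0\},\qquad\cC^*=\{n^*\cdot y>0\}.
\]
By \eqref{in}, $\cC\neq\emptyset$. Near $x_0$, either $U=\Om$, or $x_0\in\ol\F$ and $U$ contains the intersection of $\Om$ with a ball whose inner normal at $x_0$ is $\nu_\F(x_0)$. So each compact subset of $\cC$ eventually lies in $\tilde U_j$. With \eqref{in}, this gives $\chi_{\tilde U_j}\to\chi_\cC$ a.e. The same holds for $\tilde V_j$ and $\cC^*$.

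By \eqref{growth}, $\tilde u_j\ge c|x|^{3/2}-1$ on $\tilde U_j$. Then \eqref{dual} gives $0\le\tilde v_j\le C(1+|y|^3)$ on $\R^n$. So the convex set $\tilde V_j\cap\{\tilde v_j<1\}$ contains $\tilde V_j\cap B_c$. Its volume is bounded by Lemma \ref{sec}, so it lies in $B_C$. We may therefore exchange the roles of $u$ and $v$ in these bounds.

Along a subsequence, $\tilde u_j\to u_\infty$ and $\tilde v_j\to v_\infty$ locally uniformly in $\R^n$. The gradients are locally bounded and converge a.e. Passing to the limit in the rescaled plans, we obtain
\begin{equation}\label{plan}
\int_\cC\psi(x,Du_\infty(x))\,dx=\int_{\cC^*}\psi(Dv_\infty(y),y)\,dy
\end{equation}
for all $\psi\in C_c(\R^{2n})$, and hence for all Borel $\psi\ge0$.

\emph{Step 2: homogeneity.} We use \eqref{defect} at height $h=2^ih_j$. By \eqref{axes}, the rescaled centres $a_h,a_h^*$ tend to $0$ as $j\to\infty$. Given a compact subset of $\cC$, fix $i$ so large that $s\le\frac12$ there for all large $j$. Then \eqref{defect} shows that $A-s\to0$ in $L^1$ on this set. Therefore
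\[
x\cdot D^2u_\infty\,x=x\cdot Du_\infty\quad\text{in }\cC
\]
in the sense of distributions. This says that $x\cdot Du_\infty-2u_\infty$ is homogeneous of degree zero. It is $O(|x|)$ near the origin, so it vanishes. Thus $u_\infty$ is homogeneous of degree two in $\cC$, and $u_\infty\approx|x|^2$ there by Step 1. The same holds for $v_\infty$ in $\cC^*$.

\emph{Step 3: $\cC$ is a half-space.} We have $x\cdot Du_\infty=2u_\infty$ and $y\cdot Dv_\infty=2v_\infty$. So \eqref{plan} gives
\begin{gather*}
m_0:=\int_\cC e^{-u_\infty}=\int_{\cC^*}e^{-v_\infty},\\
m_i:=\int_\cC(n_i\cdot x)(n^*\cdot Du_\infty)e^{-u_\infty}=\int_{\cC^*}(n_i\cdot Dv_\infty)(n^*\cdot y)e^{-v_\infty}>0,\quad i=1,2.
\end{gather*}
The divergence theorem for the field $(n^*\cdot y)e^{-v_\infty}n_i$ in $\cC^*$ gives $(n_i\cdot n^*)m_0=m_i$. Hence $n_i\cdot n^*>0$ for $i=1,2$. If $n_1\ne n_2$, the divergence theorem for $(n_1\cdot x)e^{-u_\infty}n^*$ in $\cC$ gives
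\[
0=(n_1\cdot n^*)m_0-m_1=-(n_2\cdot n^*)\int_{\{n_2\cdot x=0<n_1\cdot x\}}(n_1\cdot x)e^{-u_\infty}\,d\mathcal H^{n-1}<0.
\]
So $n_1=n_2$. After multiplying all $N_j$ on the right by a fixed unimodular matrix, we have $n_1=n_2=n^*=e_n$.

\emph{Step 4: conclusion.} By \eqref{plan}, $\p_nu_\infty\ge0$ in $\cC$. So $u_\infty(x',|x_n|)$ is convex on $\R^n$, and its gradient preserves Lebesgue measure. It is thus an entire Alexandrov solution of $\det D^2u=1$. By the J\"orgens--Calabi--Pogorelov theorem (see \cite{F2}), every such solution is a quadratic polynomial. Ours is homogeneous and even in $x_n$. After a further block diagonal unimodular change, $u_\infty=\frac12|x|^2$ in $\cC$, and then $v_\infty=\frac12|y|^2$ in $\cC^*$ by \eqref{plan}. By Lemma \ref{grad}, the frames $(r_j/2,N_j)$ are $\eps$-flat for large $j$. Finally, $\nu_i\cdot\nu^*$ has the same sign as $\tilde\nu_i\cdot\tilde\nu^*$.
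\end{proof}

\section{Log-Lipschitz estimate}\label{S7}

Proposition \ref{blow} says that the corner of $U$ opens up under affine rescaling. We now compute the speed at which it does so.

\subsection{Improvement of flatness}
An admissible frame is \emph{adapted}, with slope $\kappa\ge0$, if $F_0=1$, $\tilde\nu^*=e_n$, and $\tilde\nu_1,\tilde\nu_2$ are positive multiples of $e_n+\kappa e_1$, $e_n-\kappa e_1$. By convexity, $\tilde V\subset\{y_n>0\}$ in such a frame. On this half-space define
\[
\Phi(y)=-\frac1\pi\operatorname{Re}(\zeta^2\log\zeta),\qquad\zeta=y_n+iy_1.
\]
Let $J=e_1\otimes e_1-e_n\otimes e_n$. For $0<\theta<1$ and $\sigma=\frac1\pi\log\frac1\theta$, a direct computation gives
\begin{equation}\label{Phi}
\Delta\Phi=0,\qquad\p_n\Phi=|y_1|\ \text{ on }\{y_n=0\},\qquad\theta^{-2}\Phi(\theta y)=\Phi(y)-\sigma\,y\cdot Jy.
\end{equation}
The \emph{excess} of an adapted frame is
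\[
\X=\min_{p\perp e_n}\ \sup_{\tilde V\cap B_1}\big|\tilde v-p\cdot y-\tfrac12|y|^2-\kappa\Phi\big|.
\]
Suppose that $\X,\delta,\kappa^{5/4}\le\eta$, with $\eta$ small, and let $p$ attain the minimum. If $p\ne0$, use $\tilde v\ge0$ at the point $-\eta^{2/5}p/|p|+C\delta e_n\in\tilde V$. We find
\begin{equation}\label{p}
|p|\le C\eta^{2/5},\qquad\sup_{\tilde V\cap B_1}\big|\tilde v-\tfrac12|y|^2\big|\le C\eta^{2/5}.
\end{equation}

\begin{lemma}\label{improve}
There are $\theta,\eps_0>0$, with $\theta^\alpha\le\frac14$, such that the following holds. Let $(r,N)$ be adapted, and suppose
\[
\X\le\eta,\qquad\kappa^{5/4}\le\eta,\qquad\delta\le\eps_0\eta,\qquad\eta\le\eps_0.
\]
Then there is a matrix $M=I+\sigma\kappa J+O(\eta)$, with $\det M=1$ and with $e_1,e_n$ as eigenvectors, such that $(\theta r,NM)$ is adapted. Its slope and excess satisfy
\[
\kappa'=\kappa\big(1-2\sigma\kappa+O(\eta)\big),\qquad\X'\le\tfrac12\theta^\alpha\eta.
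\]
The constants in $O(\eta)$ depend only on $n$ and $\alpha$.
\end{lemma}

\begin{proof}
We fix $\theta=\theta(n,\alpha)$ at the end. It suffices to take any sequence of such frames with $\eta\to0$ and $\delta=o(\eta)$, and to prove the conclusion along a subsequence. We omit the index. Note that $\kappa\le\eta^{4/5}$. Put
\[
\Psi(y)=p\cdot y+\tfrac12|y|^2+\kappa\Phi(y+\eta e_n),\qquad\varphi=(\tilde v-\Psi)/\eta.
\]
Then $|\varphi|\le2$ in $\tilde V\cap B_1$, and $\varphi(0)\to0$.

\emph{Step 1: the linearised problem.} Let $\mathcal G(x)=x_n-\kappa|x_1|$. By \eqref{p} and Lemma \ref{grad}, $|D\tilde v|\le1$ in $\tilde V\cap B_{7/8}$. So \eqref{eq} and \eqref{on} give
\begin{equation}\label{true}
\det D^2\tilde v=1+o(\eta)\ \text{ in }\tilde V\cap B_{7/8},\qquad\mathcal G(D\tilde v)=o(\eta)\ \text{ on }\p\tilde V\cap B_{7/8}.
\end{equation}
In $B_1^+$ we have $\|D^2\Phi(y+\eta e_n)\|\le C|\log\eta|$. On $\p\tilde V\cap B_1$ we have $0\le y_n\le C\delta$, and so $\p_n\Phi(y+\eta e_n)=|y_1|+O(\eta|\log\eta|)$. The quantities $\kappa^2\log^2\eta$, $\kappa\eta|\log\eta|$ and $\kappa|p|$ are all $o(\eta)$. Hence, for any fixed $\chi\in C^2(\R^n)$,
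\begin{equation}\label{approx}
\begin{aligned}
\det D^2(\Psi+\eta\chi)&=1+\eta\Delta\chi+o(\eta)&&\text{in }\tilde V\cap B_{7/8},\\
\mathcal G(D(\Psi+\eta\chi))&=\eta\,\p_n\chi+o(\eta)&&\text{on }\p\tilde V\cap B_{7/8}.
\end{aligned}
\end{equation}

By Remark \ref{rint}, $D^2\tilde v\to I$ locally uniformly in $B_{7/8}^+$. Subtracting the equations for $\tilde v$ and $\Psi$, we get $a^{ij}\varphi_{ij}=o(1)$, with continuous coefficients $a^{ij}\to\delta^{ij}$ locally uniformly. By linear interior estimates, a subsequence of $\varphi$ converges locally uniformly in $B^+_{7/8}$ to a harmonic function $\varphi_\infty$, with $|\varphi_\infty|\le2$.

\emph{Step 2: convergence up to the boundary.} Extend $\varphi_\infty$ evenly in $y_n$, and let $H$ be its Poisson integral in $B_{3/4}$. We claim that
\begin{equation}\label{conv}
\sup_{\tilde V\cap B_{1/2}}|\varphi-H|\to0.
\end{equation}
Let $b$ be a smooth function on $\p B_{3/4}$, even in $y_n$, with $\varphi_\infty\le b\le2$ and $b=2$ near the equator. Let $H_b$ be its harmonic extension. For $t>0$ put $\chi=H_b-t(y_n+y_n^2)$. Then $\Delta\chi=-2t$, and $\p_n\chi=-t$ on $\{y_n=0\}$. Consider a maximum point of $\varphi-\chi$ on $\ol{\tilde V}\cap\ol B_{3/4}$, far along the sequence.

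If the point lies in $\tilde V\cap B_{3/4}$, where $\tilde v$ is $C^2$, then $0\le D^2\tilde v\le D^2(\Psi+\eta\chi)$ there. This contradicts \eqref{true} and \eqref{approx}. If it lies in $\p\tilde V\cap B_{3/4}$, then $D(\Psi+\eta\chi)-D\tilde v$ is a nonnegative multiple of the inner normal, which is close to $e_n$. So $\mathcal G(D\tilde v)\le\mathcal G(D(\Psi+\eta\chi))=-t\eta+o(\eta)$, again a contradiction.

The maximum is therefore attained on $\p B_{3/4}$, where $\varphi\le b+o(1)$. Hence $\varphi\le H_b+2t+o(1)$. Letting $t\to0$ and $b\to\varphi_\infty$ in $L^1(\p B_{3/4})$ gives the upper bound in \eqref{conv}. The lower bound is symmetric, since $\Psi+\eta\chi$ is convex for small $\eta$.

\emph{Step 3: the new frame.} The harmonic function $H$ is even in $y_n$, with $|H|\le2$ and $H(0)=0$. So
\[
H(y)=p'\cdot y+\tfrac12y\cdot Sy+O(|y|^3),
\]
where $p'\perp e_n$, $\operatorname{tr}S=0$ and $S_{in}=0$ for $i<n$. All bounds here depend only on $n$. Put $\mathsf A=I-2\sigma\kappa J+\eta S$. By \eqref{conv} and \eqref{Phi}, there is $p''\perp e_n$ such that
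\[
\big|\theta^{-2}\tilde v(\theta y)-p''\cdot y-\tfrac12y\cdot\mathsf Ay-\kappa\Phi(y)\big|\le C_n\theta\eta+o(\eta)\quad\text{in }\theta^{-1}\tilde V\cap B_2.
\]
Since $J$ and $S$ are trace free, $\det\mathsf A=1+o(\eta)$.

Let $M$ be the upper triangular matrix with positive diagonal such that $M^t\mathsf AM=(\det\mathsf A)^{1/n}I$. Then $\det M=1$ and $M=I+\sigma\kappa J+O(\eta)$. The vector $e_1$ is an eigenvector. Like $\mathsf A$, the matrix $M$ preserves $\R e_n$ and $e_n^\perp$. Therefore $(\theta r,NM)$ is adapted, with slope $\kappa'=\kappa M_{nn}/M_{11}$, which has the stated form. In $B_1^+$,
\[
\kappa\Phi(My)-\kappa'\Phi(y)=O(\kappa^2+\kappa\eta)=o(\eta).
\]
Hence $\X'\le C_n\theta\eta+o(\eta)$. It remains to choose $\theta$ with $C_n\theta\le\frac14\theta^\alpha$ and $\theta^\alpha\le\frac14$.
\end{proof}

\subsection{Iteration}

\begin{proposition}\label{iter}
For every small $\tau>0$ there is $\eps>0$ with the following property. Let $(r,N)$ be an $\eps$-flat frame at $x_0$, and let $\tilde v,\tilde V,\tilde\nu_i,F_0$ refer to this frame. Then there are matrices $G_k$, $k\ge0$, such that:
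\begin{itemize}
\item[(a)] the frames $(\theta^kr/4,NG_k)$ are $\tau$-flat, $|G_0|_*\le2$, and $|G_k^{-1}G_{k+1}|_*\le2$;
\item[(b)] $G_ke_1$ is parallel to $G_0e_1$, and
\[
\|G_k\|^2\approx\|G_k^{-1}\|^2\approx|G_ke_1|^2\approx1+k|\tilde\nu_1-\tilde\nu_2|;
\]
\item[(c)] if $x_0\notin E$, there is a quadratic polynomial $Q$ with $\det D^2Q=F_0$, $\|D^2Q-I\|\le\tau$, and $|\tilde v-Q|\le\tau|y|^{2+\alpha}$ in $\tilde V\cap B_{1/4}$.
\end{itemize}
\end{proposition}

\begin{proof}
Write the two vectors $\tilde\nu_i/(\tilde\nu_i\cdot\tilde\nu^*)$ as $\nu\pm\xi$, so that $\xi\perp\tilde\nu^*$. Take a matrix $I+O(\eps)$ sending $e_n$ to $\nu$ and $e_n^\perp$ onto $(\tilde\nu^*)^\perp$. Multiply it on the right by a suitable orthogonal matrix fixing $e_n$, and by a scalar $1+O(\eps)$. We obtain $G_0$ such that $(r/2,NG_0)$ is adapted, with $\X_0+\delta_0+\kappa_0\le C\eps$ and $\kappa_0\approx|\tilde\nu_1-\tilde\nu_2|$.

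Let $\tau_0$ be small, depending on $\tau$. Choose $\eps$ so that $\X_0,\kappa_0\le\tau_0$ and $\delta_0\le\eps_0\tau_0$. We construct adapted frames $(\theta^kr/2,NG_k)$ with $\X_k\le\eta_k$, where
\[
\eta_k=\kappa_k^{5/4}+\tau_k,\qquad\tau_k=\tau_0\delta_k/\delta_0.
\]
As long as $\eta_k\le3\tau_0$, Lemma \ref{improve} applies with $\eta=\eta_k$. It gives a matrix $M_k$, and we put $G_{k+1}=G_kM_k$. Since $M_k$ is close to $I$,
\[
\tfrac12\theta^\alpha\tau_k\le\tau_{k+1}\le\tfrac12\tau_k,\qquad\kappa_{k+1}^{5/4}\ge\tfrac12\kappa_k^{5/4}.
\]
So $\X_{k+1}\le\frac12\theta^\alpha\eta_k\le\eta_{k+1}$. Moreover,
\[
\kappa_{k+1}\le\frac{(1+C\tau_k)\kappa_k}{1+\sigma\kappa_k},\qquad\prod_k(1+C\tau_k)\le2.
\]
Taking reciprocals when $\kappa_0>0$, we deduce $\kappa_k\le2\kappa_0/(1+\sigma\kappa_0k)$. So the construction never stops, and
\begin{equation}\label{sum}
\sum_k\eta_k\le C\tau_0^{1/4}.
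\end{equation}
Part (a) follows from \eqref{p} and Lemma \ref{grad}, after halving the radii.

For (b), put $\Pi_k=\prod_{j<k}(1+2\sigma\kappa_j)$. We have $\kappa_{j+1}(1+2\sigma\kappa_j)=\kappa_j(1+O(\eta_j))$, so \eqref{sum} gives $\kappa_k\Pi_k\approx\kappa_0$. Thus $\Pi_{k+1}-\Pi_k=2\sigma\kappa_k\Pi_k\approx\kappa_0$, and
\[
\Pi_k\approx1+\kappa_0k.
\]
Each of $\|M_j\|^2$, $\|M_j^{-1}\|^2$, $|M_je_1|^2$ and $|M_j^{-1}e_n|^2$ equals $1+2\sigma\kappa_j+O(\eta_j)$. The first two give the upper bounds in (b). Since $e_1,e_n$ are eigenvectors of every $M_j$, the last two give the lower bounds.

In case (c), all $\kappa_k$ vanish. So $\|G_0^{-1}G_k-I\|\le C\tau_0$ and $\eta_k=\tau_k\le C\tau_0\theta^{k\alpha}$. In the frame $(r,N)$, the bound $\X_k\le\eta_k$ gives quadratic polynomials $Q_k$, with $D^2Q_k=(G_kG_k^t)^{-1}$ of determinant $F_0$, such that
\[
|\tilde v-Q_k|\le C\tau_0\theta^{k(2+\alpha)}\quad\text{in }\tilde V\cap B_{\theta^k/4}.
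\]
These sets contain balls of radius $c\theta^k$. Comparing consecutive $Q_k$ and summing, we see that they converge to the required $Q$.
\end{proof}

\begin{lemma}\label{epsreg}
There is $\eps_1>0$ such that, in every $\eps_1$-flat frame at a point $x_0\in\p U\setminus E$, we have $\tilde v\in C^{2,\alpha}(\ol{\tilde V}\cap B_{1/32})$ and $\|D^2\tilde v-I\|\le\frac12$ there.
\end{lemma}

\begin{proof}
Fix a small $\tau$. By Remark \ref{move} with $t=\frac12$, Proposition \ref{iter}(c) applies at each $z\in\p\tilde V\cap B_{1/2}$. Let $F$ be the right-hand side of \eqref{eq}. We get quadratic polynomials $Q_z$ with
\[
\det D^2Q_z=F(z),\quad\|D^2Q_z-I\|\le\tau,\quad|\tilde v-Q_z|\le C\tau|y-z|^{2+\alpha}\ \text{ in }\tilde V\cap B_{1/8}(z).
\]
In particular, $\|D^2Q_z-D^2Q_{z'}\|\le C|z-z'|^\alpha$.

Let $y\in\tilde V\cap B_{1/16}$, let $z$ be a nearest point of $\p\tilde V$, and let $l=|y-z|$. Remark \ref{rint}, rescaled to $B_l(y)$, gives $\|D^2\tilde v-I\|\le\frac12$ and $[D^2\tilde v]_\alpha\le Cl^{-\alpha}$ in $B_{l/2}(y)$. So $D\tilde v$ is Lipschitz and $F$ is $C^\alpha$ in $\tilde V\cap B_{1/16}$.

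The difference $\tilde v-Q_z$ solves a linear uniformly elliptic equation in $B_{l/2}(y)$. Its right-hand side is $F-F(z)$, and its coefficients have $C^\alpha$ seminorm at most $Cl^{-\alpha}$. For $|y|<\frac1{32}$, the interior Schauder estimate gives
\[
l^{-\alpha}\|D^2\tilde v-D^2Q_z\|+[D^2\tilde v]_\alpha\le C\quad\text{in }B_{l/4}(y).
\]
Together with the H\"older continuity of $z\mapsto D^2Q_z$, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
By Theorem \ref{int}, Proposition \ref{blow} and Lemma \ref{epsreg}, $v$ is locally $C^{2,\alpha}$ on $\ol V\setminus Du(E)$, with positive definite Hessian. Hence $u\in C^{2,\alpha}_{loc}(\ol U\setminus E)$. So $\F$ is locally $C^{2,\alpha}$ and, up to sign,
\begin{equation}\label{II}
\mathrm{II}(x)=\frac{(D^2u(x)-I)|_{T_x\F}}{|Du(x)-x|}.
\end{equation}
It is therefore enough to prove the two-sided estimates when $l:=\dist(x,E)>0$ is small.

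\emph{Step 1: choice of the frame.} Fix $\tau$ small compared with $\theta$ and $\eps_1$, and take $\eps$ from Proposition \ref{iter}. By Proposition \ref{blow}, Remark \ref{move} and compactness of $E$, every $x_0\in E$ has an $\eps$-flat frame $(r,N)$ with $r\approx1$ and $|N|_*\le C$. In this frame $|\tilde\nu_1-\tilde\nu_2|\approx\vartheta(x_0)$.

Let $y=Du(x)$. Choose $x_0\in E$ to minimise $h=(x-x_0)\cdot(y-Du(x_0))$. By \eqref{c11} and comparison with $\bar x$,
\begin{equation}\label{hl}
cl^3\le c|x-x_0|^3\le h\le Cl.
\end{equation}
Consider the $\tau$-flat frames at $x_0$ given by Proposition \ref{iter}(a). Let $k$ be the first index for which the coordinate $\tilde y$ of $y$ satisfies $|\tilde y|\ge\theta/8$. For small $l$ we have $k\ge1$, and so $|\tilde y|\le\frac14$. We work in this frame. Since $|\tilde x-\tilde y|\le\tau$, we have $\theta^2/100\le\tilde x\cdot\tilde y\le1$. Thus $h\approx\theta^{2k}$, and \eqref{hl} gives $k\approx|\log l|$.

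\emph{Step 2: the Hessian.} The ball $B_{\theta/20}(\tilde y)$ contains no rescaled point $\tilde y'$ of $Du(E)$. Indeed, such a point would satisfy
\[
(\tilde x-D\tilde v(\tilde y'))\cdot(\tilde y-\tilde y')\le\frac\theta{20}\Big(\frac\theta{20}+2\tau\Big)<\frac{\theta^2}{100},
\]
contrary to the choice of $x_0$.

Put $t=\theta/40$. If $\dist(\tilde y,\p\tilde V)\ge t/32$, we apply Remark \ref{rint} in $B_{t/32}(\tilde y)$. Otherwise we move the base point to the nearest point of $\p\tilde V$ and multiply the radius by $t$. The new frame is admissible, and so it is $\eps_1$-flat by Remark \ref{move}. Then Lemma \ref{epsreg} applies. In both cases $\|D^2\tilde v(\tilde y)-I\|\le\frac12$. In the original coordinates, this means
\begin{equation}\label{hess}
\xi\cdot D^2u(x)\xi\approx|(NG_k)^t\xi|^2\qquad\text{for all }\xi\in\R^n.
\end{equation}
By Proposition \ref{iter}(b),
\[
\|D^2u(x)\|\approx\|(D^2u(x))^{-1}\|\approx1+\vartheta(x_0)|\log l|.
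\]
The function $\vartheta$ is $C^\alpha$ on $E$, and $|x_0-\bar x|\le Cl^{1/3}$ by \eqref{hl}. So $|\vartheta(x_0)-\vartheta(\bar x)||\log l|\le C$, and \eqref{sharp} follows.

\emph{Step 3: the curvature.} Let $x\in\F$. The upper bound for $|\mathrm{II}(x)|$ follows from \eqref{II}. For the lower bound, note that the direction of $(NG_0)^{-1}\nu_\F(x_0)$ is close to $e_n$, and that $|NG_0|_*\le C$. So the lines spanned by $NG_0e_1$ and $\nu_\F(x_0)$ make an angle of at least $c$. For small $l$ the same holds with $\nu_\F(x)$. Since $G_ke_1$ is parallel to $G_0e_1$, there is a unit vector $\xi\in T_x\F$ with $|\xi\cdot NG_ke_1|\ge c|G_ke_1|$. By \eqref{hess} and Proposition \ref{iter}(b),
\[
\xi\cdot D^2u(x)\xi\ge c|G_ke_1|^2\ge c\|D^2u(x)\|.
\]
Hence $1+|\mathrm{II}(x)|\approx\|D^2u(x)\|$.

\emph{Step 4: the modulus of continuity.} By \eqref{sharp} and the H\"older continuity of $Du$,
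\[
\|D^2u(x)\|\le C\big(1+|\log\dist(x,\p U)|\big),\qquad\|D^2v(y)\|\le C\big(1+|\log\dist(y,\p V)|\big).
\]
The boundaries are Lipschitz, so exponential integrability follows. Moreover, two points of $\ol U$ at a small distance $r$ are joined by a path of length at most $Cr$, along which the distance to $\p U$ is at least a fixed multiple of the arclength to the nearer endpoint. Integrating $D^2u$ along this path gives the modulus $Cr(1+|\log r|)$ for $Du$, and hence for $\nu_\F$. The same argument applies to $Dv$. \qed

\section{Failure of $C^{1,1}$ regularity for the free boundary}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $\vartheta(x_0)=0$ for some $x_0\in E$, and let $y_0=Du(x_0)$. Then $y_0=x_0+R\nu_\Om(x_0)$, with $R=|x_0-y_0|$. Since $\Om$ is a ball and $y_0\notin\ol\Om$, the number $R$ exceeds the diameter of $\Om$. Hence $\Om\subset B_R(y_0)$, and \eqref{K} gives $U=\Om$. This contradicts $m<\int f$.

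So $\vartheta$ has a positive minimum on the nonempty compact set $E$, and the corollary follows from Theorem \ref{t3}.
\end{proof}

\end{document}
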